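\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm i}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathfrak B}
\newcommand{\m}{\mathbf m}
\newcommand{\x}{\mathbf x}
\newcommand{\va}{\mathsf a}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}[1]{\langle #1\rangle}

\title[KAM tori with polynomial decay for NLKG]{Full-dimensional KAM tori with polynomial decay for the nonlinear Klein--Gordon equation and their non-relativistic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct full-dimensional invariant tori with actions $I_n\sim|n|^{-2p}$ for the one-dimensional nonlinear Klein--Gordon equation with a convolution potential, for every $p>3$ and uniformly in the speed of light $c$. For the limiting Schr\"odinger equation every $p>2$ is allowed, and the statement fails for $p<2$. This answers Kuksin's question on polynomial decay for equations with a convolution potential. The Klein--Gordon solutions approach the Schr\"odinger solutions uniformly in time, at the rate $c^{-2a}$ with a loss of $4a$ derivatives, $0\le a\le1$. This rate is optimal.
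\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
A basic model of a relativistic field is the nonlinear Klein--Gordon (NLKG) equation
\begin{equation}\label{KG}
c^{-2}u_{tt}-u_{xx}+c^2u+V*u+g'(u)=0 .
\end{equation}
Here $c\ge1$, the operator $V*$ multiplies the $n$-th Fourier coefficient by $V_n\in\mathbb R$, and $g(u)=O(u^4)$ is even and real analytic near $0$. When the oscillation $e^{\ii c^2t}$ is factored out and $c\to\infty$, one formally obtains the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
\ii\varphi_t-\tfrac12\varphi_{xx}+\tfrac12V*\varphi+\tilde g'(|\varphi|^2)\varphi=0,
\qquad \tilde g(y)=\frac1{2\pi}\int_0^{2\pi}g(\sqrt{2y}\cos\vartheta)\,d\vartheta .
\end{equation}
Our aim is to construct full-dimensional invariant tori of finite regularity for both equations, and to compare their motions for all times.

Kuksin \cite[Problem 7.1]{Kuk} asked whether a Hamiltonian PDE can have full-dimensional KAM tori whose actions decay like a power of $|n|$. For NLS with a convolution potential, Bourgain \cite{Bou} obtained the decay $e^{-\sqrt{|n|}}$; see also \cite{BMP21}, and \cite{CY} for the wave equation. Cong \cite{Con} reached $e^{-\ln^\sigma|n|}$ with $\sigma>2$, the slowest decay known to us. The Sobolev tori of Biasco, Massetti and Procesi \cite{BMP23} live on a sparse set of modes. The tori found without external parameters in \cite{BGR,BP} have very rapidly decaying action parameters. In the opposite direction, Tong and Li \cite{TL} recently built a Diophantine potential for which tori with polynomial decay do not persist. So the usual Diophantine condition cannot by itself give a positive answer.

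On finite time intervals the non-relativistic limit is classical; see for instance \cite{MN}. Bambusi, Belloni and Giuliani \cite{BBG} proved that it is uniform in time along quasi-periodic solutions, and Belloni \cite{Bel} treated the complex equation. The work closest to ours is that of Cong, Li and Wu \cite{CLW}. For $g=\epsilon u^4/4$ they construct full-dimensional tori with amplitudes $|n|^{-p}e^{-r\ln^\sigma|n|}$, $\sigma>2$, uniformly in $c$. They obtain the convergence rate $c^{-3a/2}$ with a loss of $4a$ derivatives. We remove the factor $e^{-r\ln^\sigma|n|}$, and we raise the rate to the value $c^{-2a}$ known for quasi-periodic solutions.

\subsection{Main results}
We treat periodic conditions, with $\mathcal Z=\Z$ and $\phi_n=e^{\ii nx}$, and Dirichlet conditions on $[0,\pi]$, with $\mathcal Z=\{1,2,\dots\}$ and $\phi_n=\sqrt2\sin nx$. We study $\dot z_n=\ii\partial_{\bar z_n}H$, where
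\begin{equation}\label{H}
H=\sum_{n\in\mathcal Z}\xi_nz_n\bar z_n+P .
\end{equation}
For $c<\infty$,
\[
\xi_n=c\sqrt{c^2+n^2+V_n},\quad P=\frac1{2\pi}\int_0^{2\pi}g(u)\,dx,\quad
u=\sum_n\Big(\frac{c^2}{2\xi_n}\Big)^{1/2}(z_n\phi_n+\bar z_n\bar\phi_n).
\]
For $c=\infty$, we take $\xi_n=(n^2+V_n)/2$, and $P$ is the mean of $\tilde g(|\sum z_n\phi_n|^2)$. This is \eqref{NLS}.

For finite $c$ and Dirichlet conditions, \eqref{H} is exactly the real equation \eqref{KG}. For periodic conditions it is the Hamiltonian used in \cite{CLW}. It is equivalent to \eqref{KG} when $V_{-n}=V_n$, a symmetry that is imposed neither there nor here.

Let $\la n=1+|n|$, and let $\B_p$ be the space with norm $\|z\|_p=\sup_n\la n^p|z_n|$. A solution is a locally bounded curve in $\B_p$ that solves the equations coordinatewise. Put
\[
\kappa_n=\sqrt{1+n^2/c^2},\quad\lambda_n=c^2\kappa_n\quad(c<\infty),\qquad
\kappa_n=1,\quad\lambda_n=n^2/2\quad(c=\infty).
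\]
As in \cite{CLW}, the frequencies are
\begin{equation}\label{om}
\omega_n=\lambda_n+v_n/\kappa_n,\qquad v\in\Pi:=[0,1/3]^{\mathcal Z},
\end{equation}
and $\Pi$ carries the product probability measure.

\begin{theorem}\label{th1}
Let $p>3$ and $\gamma>0$. There are $\varepsilon_*,C>0$, depending only on $g,p,\gamma$, such that for every $c\in[1,\infty]$ the following holds for $v$ outside a set of measure at most $\gamma$. The $\omega_n$ are rationally independent, and there are maps $U(\zeta)\in\B_p$ and $V(\zeta)\in[-3,3]^{\mathcal Z}$ on the ball $\|\zeta\|_p<\varepsilon_*$. They extend to bounded holomorphic functions of $(\zeta,\bar\zeta)$ on the complex ball, $V$ depends only on the $|\zeta_n|$, and:
\begin{enumerate}
\item $\|U(\zeta)-\zeta\|_p\le C\|\zeta\|_p^3$. In particular, for $\varepsilon<\varepsilon_*$ the image of $\{|\zeta_n|=\varepsilon\la n^{-p}\}$ is a full-dimensional torus on which
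\[
\tfrac14\varepsilon^2\la n^{-2p}\le|z_n|^2\le4\varepsilon^2\la n^{-2p}\qquad\text{for all }n\in\mathcal Z;
\]
\item $t\mapsto U(e^{\ii\omega t}\zeta)$ solves \eqref{H} with the potential $V(\zeta)$;
\item the linearized flow along this solution has norm at most $C(1+|t|)^2$ on $\B_p$.
\end{enumerate}
For $c=\infty$ the same holds for every $p>2$.
\end{theorem}

For $g=\epsilon u^4/4$, scaling turns small amplitude into small $\epsilon$. To compare the two equations, write $\omega^\infty_n=n^2/2+v_n$ and use the \emph{matched frequencies}
\begin{equation}\label{match}
\omega_n^c=c^2+\omega_n^\infty\quad(|n|\le\sqrt c),\qquad
\omega_n^c=\lambda_n+v_n/\kappa_n\quad(|n|>\sqrt c).
\end{equation}
Let $\mathcal E$ be the set of $c$ such that $\operatorname{dist}(2c\sqrt{k^2-1},\Z)\le c^{-1/2}$ for some integer $2\le k\le c^{1/10}$. Its measure in $[1,T]$ is $O(T^{3/5})$.

\begin{theorem}\label{th2}
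Let $p>3$ and $\gamma>0$. There are $\varepsilon_*,C,\beta>0$ and sets $\mathcal G_c\subset\mathcal G_\infty\subset\Pi$, $c\ge1$, of measure at least $1-\gamma$, with the following properties. For $v\in\mathcal G_c$, the conclusions of Theorem~\ref{th1} hold for $\omega^c$ and $\omega^\infty$, with maps $U^c$ and $U^\infty$. For $0\le a\le1$ and $\|\zeta\|_p<\varepsilon_*$,
\begin{equation}\label{rate}
\sup_{t\in\mathbb R}\big\|e^{-\ii c^2t}U^c(e^{\ii\omega^ct}\zeta)-U^\infty(e^{\ii\omega^\infty t}\zeta)\big\|_p\le Cc^{-2a}\|\zeta\|_{p+4a}.
\end{equation}
Moreover $\operatorname{meas}(\mathcal G_\infty\setminus\mathcal G_c)\le Cc^{-\beta}$ for $c\notin\mathcal E$, and $\beta=\beta(p)\to\infty$ as $p\to\infty$.
\end{theorem}

If $c_m\notin\mathcal E$ and $\sum c_m^{-\beta}<\infty$, then by the Borel--Cantelli lemma almost every $v\in\mathcal G_\infty$ lies in $\mathcal G_{c_m}$ for all large $m$. For $a>0$, one fixed NLS solution is then the limit along the whole sequence.

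\begin{theorem}\label{th3}
\textup{(i)} Let $p>3$ and $0\le a\le1$. Let $\varphi$ be an NLS solution given by Theorem~\ref{th1} with exponent $p+4a$, where $|\zeta_n|=\varepsilon\la n^{-p-4a}$ and $\varepsilon$ is small. For large $c$, every solution $z$ of \eqref{H} with any $\|V\|_\infty\le3$ satisfies
\[
\sup_{0\le t\le1}\|e^{-\ii c^2t}z(t)-\varphi(t)\|_p\ge C^{-1}\varepsilon c^{-2a}.
\]
\textup{(ii)} Let $1<p<2$ and $c=\infty$, with periodic conditions. There is a polynomial $g$ such that, for almost every $v$, no ball of $\B_p$ carries maps $U,V$ as in Theorem~\ref{th1} satisfying \textup{(1)} and \textup{(2)}.
\end{theorem}

\begin{remark}
We do not settle the range $2<p\le3$ for finite $c$, nor the endpoint $p=2$. The example in Theorem~\ref{th3}(ii) is not the cubic equation. As in \cite{Bou,Con,CLW}, the potential is chosen together with the torus. Property (3) excludes exponential instability, but it is weaker than the normal form around the torus in \cite{CLW}. Properties (1), (2) and \eqref{rate} also hold in the spaces of \cite{CLW}; see Remark~\ref{weights}.
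\end{remark}

\subsection{Comments and outline of the proof}\

\textbf{(i) Small divisors.} A Diophantine bound loses a fixed power of the indices at every step, which polynomial weights cannot afford.

\emph{Our approach.} We measure a Hamiltonian by the sum of the $q$-th powers of its coefficients, with $q<1/2$, and reveal $v$ through a sequence of shrinking boxes. At scale $\eta$ we remove all terms with divisor larger than $\eta$ and keep the others. Coefficients are bounded uniformly on the current box, so the expected $q$-mass of the remaining terms is proportional to $\eta$. Their size is then about $\eta^{1/q}\ll\eta^2$, which is enough to continue. The exponent $1/2$ agrees with Chirikov's overlap heuristic \cite{Chi}. Fractional powers are familiar from localization theory \cite{AM}, and are used in \cite{TL} for a single homological equation.

\textbf{(ii) High modes.} For $|n|\gg c$ the frequency $\omega_n$ varies only by $1/\kappa_n$, and the differences $\omega_{n+h}-\omega_n$ accumulate.

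\emph{Our approach.} We first remove all terms with large divisors, in the spirit of the regularizing normal form of \cite{BGR}, and count the rest. We then group monomials into families of T\"oplitz type; compare \cite{EK,BBP}. The variables $J_n$ and the role of the third largest index come from \cite{Bou}, the shrinking action domains from \cite{Arn}, and the change of parameters from \cite{Pos}.

\textbf{(iii) The rate.} Rather than compare two iterations, we compare the Taylor coefficients of $U^c$ and $U^\infty$. They are holomorphic in $c^{-2}$, and the Schwarz lemma applies.

Section~\ref{s2} prepares the Hamiltonian and Section~\ref{s3} introduces the norm. Section~\ref{s4} contains the KAM theorem and Section~\ref{s5} the comparison. The main theorems are proved in Section~\ref{s6} and the measure estimate in Section~\ref{s7}. Two technical lemmas are proved in the Appendix.

\section{Structure of the Hamiltonian}\label{s2}

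From now on $z^+=z$ and $z^-=\bar z$ are independent complex variables. Constants do not depend on $c$. The parameter is
\[
\xi\in\mathcal O:=\{\xi\in\mathbb C^{\mathcal Z}:\ \sup_n\kappa_n|\xi_n-\lambda_n|<3/4\}.
\]
If $\xi_n=\lambda_n+y/\kappa_n$ is real, then $V_n=2y+y^2/(c\kappa_n)^2\in[-3,3]$. Since $0\le c^2+n^2/2-\lambda_n\le n^4/(8c^2)$, both \eqref{om} and \eqref{match} satisfy
\begin{equation}\label{law}
\kappa_n|\omega_n-\lambda_n|\le2/3,\qquad 1\le\kappa_n\,\partial\omega_n/\partial v_n\le\sqrt2 .
\end{equation}

In this section we work on the circle. The Dirichlet problem is the restriction to $z_{-n}=-z_n$ of the periodic problem with $\xi_{-n}=\xi_n$ and $\xi_0=\lambda_0$. The construction below respects this symmetry. Consider series
\begin{equation}\label{tuples}
R=\sum_{d\ge4\text{ even}}\ \sum_{\sigma_1n_1+\dots+\sigma_dn_d=0}R^{\boldsymbol\sigma}_{\mathbf n}(\xi)\,z_{n_1}^{\sigma_1}\cdots z_{n_d}^{\sigma_d},
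\qquad|R^{\boldsymbol\sigma}_{\mathbf n}|\le C^d\prod_i\kappa_{n_i}^{-1/2},
\end{equation}
with symmetric coefficients holomorphic on $\mathcal O$. The perturbation $P$ has this form.

\begin{lemma}[Preliminary normal form]\label{pre}
Let $p>2$. On a ball of $\B_p$ there is a symplectic map $z\mapsto z+O(\|z\|_p^3)$, holomorphic in $(z,\xi)$, that transforms $H$ into $\sum\xi_nz_n\bar z_n+R$. Here $R$ satisfies \eqref{tuples} and contains only tuples with
\begin{equation}\label{res}
|\sigma_1\lambda_{n_1}+\dots+\sigma_d\lambda_{n_d}|\le d .
\end{equation}
The constants depend only on $p$ and on the bound \eqref{tuples} for $P$. The $\lambda_n$ may be complex.
\end{lemma}

\begin{proof}
Let $|R_d|=\sup|R^{\boldsymbol\sigma}_{\mathbf n}|\prod\kappa_{n_i}^{1/2}$ in degree $d$. Put $|R|_r=\sum r^{d-2}|R_d|$ and $|R|_r'=\sum d\,r^{d-2}|R_d|$. Momentum determines the contracted index in a Poisson bracket, so $|\{R,F\}|_r\le2|R|_r'|F|_r'$.

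Write $H=N+A+B$, where $N$ is quadratic and $A$ collects the tuples satisfying \eqref{res}. The divisors of $B$ are at least $d/4$ on $\mathcal O$. Hence $\{N,F\}+B=0$ has a solution with $|F|'_r\le4|B|_r$. The time-one map of $F$ transforms $H$ into $N+A+E$. Since $|R|'_{re^{-\rho}}\le C\rho^{-1}|R|_r$, the Lie series gives
\[
|E|_{re^{-\rho}}+\rho|E|'_{re^{-\rho}}\le C|B|_r\big(|A|'_r+\rho^{-1}|B|_r\big)\qquad\text{if }C|B|_r\le\rho\le1 .
\]
Start with $r$ so small that $\epsilon_0=|P|_r'$ is small, and use $\rho=2^{-k}$ at step $k$. By induction $|B|\le4^{-k}\epsilon_0$ and $|A|'\le2\epsilon_0$. As $\B_p$ is a convolution algebra, the $k$-th vector field is $O(4^{-k}\|z\|_p^3)$ on a fixed ball. So the compositions converge.
\end{proof}

Two entries $(n,+)$ and $(n,-)$ of a tuple form a \emph{pair}. The next lemma is proved in Section~\ref{a1}.

\begin{lemma}[Counting]\label{count}
Let $b,\delta>0$. Put $x_n=\la n^{-3/2-b}\kappa_n^{1/4}$ if $c<\infty$, and $x_n=\la n^{-1-b}$ if $c=\infty$. For even $k$ with $2\le k\le d$,
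\[
\sum\kappa_{n_1}^{-1-\delta}x_{n_3}\cdots x_{n_k}\le C^d .
\]
The sum runs over tuples without pairs such that $|n_1|\ge\dots\ge|n_k|$, $\sum\sigma_in_i=0$ and $|\sum\sigma_i\lambda_{n_i}|\le d$.
\end{lemma}

\section{The norm of the Hamiltonian}\label{s3}

\subsection{Representation and norm}
Put $b=(p-3)/12$, or $b=(p-2)/12$ if only $c=\infty$ is considered. Set
\[
L=1+\frac5b,\qquad\delta=\min\Big\{\frac1{100},\frac b{3p+4},\frac1{12L}\Big\},\qquad q=\frac12-3\delta .
\]
We use independent variables $\x=(z^+,z^-,J)$. The vector field $X_F$ of a function $F(\x)$ is
\begin{equation}\label{XF}
\dot z_n^\sigma=\ii\sigma\big(\partial_{z_n^{-\sigma}}F+z_n^\sigma\partial_{J_n}F\big),\qquad
\dot J_n=-\ii\sum_{\sigma=\pm}\sigma z_n^\sigma\partial_{z_n^\sigma}F .
\end{equation}
It is tangent to each leaf $\Sigma_I=\{z_n\bar z_n-J_n=I_n\ \forall n\}$, and there it is the usual Hamiltonian vector field. We regard $I$ as a parameter in the complex unit ball of $\B_{2p}$.

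For a monomial $\m=J^\beta z^k\bar z^{k'}$ put $\ell(\m)=k-k'$, $|\ell|=\sum|\ell_n|$ and $d=2|\beta|+|k|+|k'|$. Let $n_1^*\ge\dots\ge n_d^*$ be the moduli of its indices, with $J_n$ counted twice. In a \emph{Hamiltonian}, every monomial has even degree $d\ge4$. It satisfies $\sum n\ell_n=0$ in the periodic case, and $\sum\pm n_i^*=0$ for some signs in the Dirichlet case. Poisson brackets preserve these conditions, and they imply
\begin{equation}\label{poly}
n_1^*\le n_2^*+\dots+n_d^* .
\end{equation}

Coefficients may depend on $c$ in a set $\mathcal C$, and on other parameters. For $f=\sum f_\m\m$ put $\underline f=\sum\sup|f_\m|^q\,\m$, the supremum being over the other parameters. Write $\preceq$ for coefficientwise inequality. Since $q<1$,
\[
\underline{f+g}\preceq\underline f+\underline g,\qquad\underline{fg}\preceq\underline f\,\underline g .
\]
For $K\ge1$ and $0<r\le3$, put $t_n=\kappa_n/K$ and
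\begin{align*}
w_n&=\la n^{-pq}\max(1,t_n)^{1/2+2\delta}\max(1,\la n^b/K)^2,&\tau_n&=\min(1,t_n)^{1/2},\\
D_n&=\max\big(1,\min(t_n^{1/2},K^{3\delta L}t_n^q)\big),&A_n&=\max(1,t_n)^{-1/2-4\delta}.
\end{align*}
The weights of the variables are $[z_n^\pm]=e^rw_n$ and $[J_n]=\frac12\tau_ne^{2r}w_n^2$. They extend multiplicatively to monomials.

\begin{definition}
Let $o\in\{0,+,-\}$ and $z_j^0=1$. A \emph{pattern} of type $0$ is a constant map $\pi(j)=\m$. A pattern of type $+$ or $-$ is a map $\pi(j)=\m z^{\sigma}_{\pm j+h}$, with fixed $\m$, $h$ and signs. We call $z^\sigma_{\pm j+h}$ its \emph{moving factor}. A pattern is \emph{diagonal} if $\pi(j)=\m z_j^o$ for all $j$. Put $\Lambda_\pi=\max(1,\la h^b/K)^2$, with $h=0$ in type $0$.

A \emph{cover} of type $o$ of a sequence of series $f=(f_j)_{j\in\mathcal Z}$ is a family $e_{\pi j}(c)\ge0$ with
\[
\underline{f_j}\preceq\sum_\pi e_{\pi j}\frac{[z_j^o]}{[\pi(j)]}\,\pi(j)\qquad(j\in\mathcal Z,\ c\in\mathcal C).
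\]
Terms whose moving index lies outside $\mathcal Z$ are omitted. Let $N_o(f)$ be the infimum over covers of the \emph{cost} $S_1+S_2$, where
\[
S_1=\sum_\pi\Lambda_\pi\sup_{c,j}D_je_{\pi j},\qquad
S_2=\sup_c\sum_{\pi\text{ not diagonal}}\Lambda_\pi\sum_jA_je_{\pi j}.
\]
The norm of a Hamiltonian is
\begin{equation}\label{norm}
\|H\|_{K,r}=N_0\big((\partial_{J_j}H)_j\big)+\sum_{\sigma=\pm}N_\sigma\big((\tau_j^{-1/q}\partial_{z_j^{-\sigma}}H)_j\big).
\end{equation}
\end{definition}

This norm is countably subadditive, homogeneous of degree $q$, and monotone in $r$ and in the moduli of the coefficients. A cover of $H$ consists of covers of the three sequences in \eqref{norm}. A term $(\pi,j)$ corresponds to the monomial $J_j\pi(j)$ or $z_j^{-\sigma}\pi(j)$, and $d,\ell,n_i^*$ will refer to that monomial. We always discard terms whose monomial does not occur in $H$. For a diagonal pattern, $\ell$ does not depend on $j$.

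\subsection{Properties of the norm}

\begin{lemma}[Change of weights]\label{change}
Let $\theta=K/K'\le1$ and $r'=r-\rho$, with $0<\rho\le1$. Primes refer to $(K',r')$, and $\nu_n=w_n'/w_n\le1$. A cover $e$ of $H$ gives a cover $e'$ with
\begin{equation}\label{ee}
e'_{\pi j}\le Cd^Ce^{-\rho d/2}\,\frac{\tau_j}{\tau_j'}\,\nu_{n_3^*}\nu_{n_4^*}\,e_{\pi j}.
\end{equation}
Moreover
\begin{equation}\label{ratios}
\Lambda'_\pi\le\Lambda_\pi,\qquad D_j'\frac{\tau_j}{\tau_j'}\le\theta^{-1/2}D_j,\qquad A_j'\frac{\tau_j}{\tau_j'}\le\theta^{-1/2-4\delta}A_j .
\end{equation}
Hence $\|H\|_{K',r'}\le C\rho^{-C}\theta^{-1}\|H\|_{K,r}$. If $H$ depends only on $J$, then $\|H\|_{K',r}\le\theta^{1/2}\|H\|_{K,r}$.
\end{lemma}

\begin{proof}
Rescaling multiplies $e_{\pi j}$ by at most $e^{-\rho(d-2)}(\tau_j/\tau_j')\nu_j^{-2}\prod_i\nu_{n_i^*}$. The sequence $\nu_n$ is nonincreasing in $|n|$, and $\nu_{n_2^*}\le Cd^C\nu_{n_1^*}$ by \eqref{poly}. This gives \eqref{ee}. The bounds \eqref{ratios} follow from $t_j'=\theta t_j$ and $3\delta L\le q$. Finally, $[J_n]$ drops by at least the factor $\theta^{1/2}$ for every $n$. If $H=H(J)$, every monomial of $\partial_{J_j}H$ contains some $J_n$.
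\end{proof}

Put $|\x|_K=\sup_n\max\big(\la n^p|z_n^\pm|,\ \tau_n^{-1/q}\la n^{2p}|J_n|\big)$. Then
\begin{equation}\label{xK}
|\x|_K\le|\x|_{K'}\le\theta^{-1/(2q)}|\x|_K .
\end{equation}

\begin{lemma}[Vector field]\label{field}
If $|\x|_K<3$, then $|X_H(\x)|_K\le C\|H\|_{K,1}^{1/q}$.
\end{lemma}

\begin{proof}
Replace $w_n$ by $\la n^{-pq}$ and $r=1$ by $2/3$, keeping $\tau_n$. As in \eqref{ee}, the cover grows by at most a constant factor. Now $|\va|^q\le[\va]$ for every variable $\va$. Thus $|\partial_{J_j}H|^q\le C\|H\|$ and $|\partial_{z_j^\pm}H|^q\le C\tau_j\la j^{-pq}\|H\|$. Insert these bounds in \eqref{XF}.
\end{proof}

\begin{lemma}[Flow]\label{flow}
If $C\|F\|_{K,r}\le\rho\le1$, then
\[
\sum_{k\ge1}\|X_F^kH/k!\|_{K,r-\rho}\le C\rho^{-1}\|F\|_{K,r}\|H\|_{K,r}.
\]
\end{lemma}

The usual proof by iterated brackets does not apply, because $1/k!$ only contributes $k!^{-q}$. We give another proof in Section~\ref{a2}.

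\begin{lemma}[Integrable terms]\label{integ}
Suppose that all monomials of $R^0$ have $\ell=0$. On $\Sigma_I$ one has $R^0=\mathrm{const}+\hat\xi\cdot J+\hat Z(J)$, where $\hat Z=O(J^2)$ and
\[
\sup_jD_j|\hat\xi_j|^q+\|\hat Z\|_{K,r-\rho}\le C\rho^{-1}\|R^0\|_{K,r}\qquad(0<\rho\le1,\ r-\rho\ge1).
\]
\end{lemma}

\begin{proof}
Substitute $z_n\bar z_n=I_n+J_n$. The $J_j$-derivative of the result comes from the same substitution in $\partial_{J_j}R^0+\bar z_j^{-1}\partial_{z_j}R^0$. Both $|I_n|^q$ and $[J_n]$ are at most $\frac12[z_n]^2$, so the substitution does not increase costs. Diagonal patterns give patterns of type $0$. If $\pi$ is not diagonal, $\bar z_j$ divides $\pi(j)$ for at most $d$ values of $j$, and we use a separate pattern for each. The loss $\rho$ absorbs the factor $d$.
\end{proof}

\begin{lemma}[Initial bound]\label{init}
If $R$ satisfies \eqref{tuples} and \eqref{res}, and $\varepsilon$ is small, then $\|\varepsilon^{-2}R(\varepsilon\,\cdot)\|_{K,2}\le CK\varepsilon^{2q}$ for any set $\mathcal C$.
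\end{lemma}

\begin{proof}
By Lemma~\ref{change} we may take $K=1$ and $r=3$. Then $\tau_n=1$, $D_n=\kappa_n^q$, $A_n=\kappa_n^{q-1-\delta}$ and $\Lambda_\pi=\la h^{2b}$. Put $y_n=w_n\kappa_n^{-q/2}$. Our choice of constants gives $\la n^{2b}y_n\le x_n\le\la n^{-1-b}$.

Consider a tuple and the differentiated entry, of index $j$. If this entry belongs to a pair, take its partner as the moving factor; the pattern is then diagonal. Otherwise set aside a maximal family of disjoint pairs, and take the largest other entry that is left. In both cases the moving index is $j'=\pm j+h$, where $\pm h$ is the momentum of the other $d-2$ entries, and $|j|\le d|j'|$. In the Dirichlet case, passing to the moduli of the indices splits a pattern into at most four. The tuple contributes
\[
\kappa_j^qe_{\pi j}\le C^d\varepsilon^{q(d-2)}y_j^{-2}\prod_iy_{n_i}.
\]
Now $y_{j'}\le d^Cy_j$, and $\la h$ is at most the product of $\la{n_i}$ over the other entries. So degree $d$ contributes at most $C^d\varepsilon^{q(d-2)}(\sum_n\la n^{-1-b})^{d-2}$ to $S_1$.

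In $S_2$, summing over the pairs set aside costs $C^d$. Order the remaining entries by decreasing modulus. We claim that
\[
\la h^{2b}\kappa_j^{-1-\delta}y_j^{-2}\prod_iy_{n_i}\le d^C\kappa_{n_1}^{-1-\delta}\prod_{i\ge3}x_{n_i}.
\]
If $j$ is one of the first two entries, use $\la h\le\prod_{i\ge3}\la{n_i}$. Otherwise use $\la h\le d\la{n_1}$ and the fact that $\la n^{2b}\kappa_n^{1+\delta}y_n^2$ decreases in $|n|$, up to a constant factor. Lemma~\ref{count} now bounds the contribution by $C^d\varepsilon^{q(d-2)}$. Sum over $d\ge4$.
\end{proof}

\section{KAM theorem}\label{s4}

\subsection{Cells and small divisors}
Let $K_0$ be large and $\chi=\delta/10$. Set
\[
K_{s+1}=K_s^{1+\chi},\qquad\eta_s=K_s^{-1-4\delta},\qquad\mu_s=K_s^{1/b},\qquad r_s=1+\frac1{s+1}.
\]
We write $C_s$ for factors $C(s+1)^C$. For large $K_0$ they are smaller than any given positive power of $K_s$.

A \emph{cell} of level $s$ is a set $Q=\mathcal C\times B$. Here $B$ is one of the finitely many boxes obtained by bisecting the factors of $\Pi$ as follows.
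\begin{itemize}
\item In an \emph{individual} cell, $\mathcal C=\{c\}$ with $c<\infty$. The $n$-th factor is bisected until its length is at most $\eta_s\kappa_n$.
\item In a \emph{shared} cell, $\mathcal C=\{\infty\}$ or $\mathcal C=[\mu_s^{10},\infty)\setminus\mathcal E$. Only the factors with $|n|\le\mu_s^4$ are bisected, until their length is at most $\eta_s$.
\end{itemize}
Shared cells with finite speeds are used only for the matched frequencies. To $(c,v)$ we attach at each level the shared cell containing it, if there is one, and otherwise the individual cell. These cells are nested.

Let $v$ be uniform in a box of level $s$. If $\kappa_n\le K_{s+1}$, then by \eqref{law} $\omega_n$ is uniform on an interval of length at least $\eta_s/3$. Hence, if $\ell_n\ne0$ for such an $n$,
\begin{equation}\label{ball}
\mathbb P(|\omega\cdot\ell-y|\le\epsilon)\le6\epsilon/\eta_s\qquad(y\in\mathbb R,\ \epsilon>0).
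\end{equation}

Put $|\xi|_s=\eta_s^{-1}\sup_n\max(1,\kappa_n/K_s)|\xi_n|$, so that $|\xi|_s\le\frac14|\xi|_{s+1}$. For $c\in\mathcal C$, let $\mathcal O_Q\subset\mathcal O$ be the open neighbourhood of $\omega(B)$ of radius $1$ in this norm. We write $\|\cdot\|_Q$ for the norm with $(K_s,r_s)$, speeds in $\mathcal C$, and suprema over $\xi\in\mathcal O_Q$ and $I$.

Let $Q'=\mathcal C'\times B'\subset Q$ have level $s+1$, and let $c\in\mathcal C'$. A vector $\ell\ne0$ is \emph{small} if $|\omega(v)\cdot\ell|\le3|\ell|\eta_{s+1}$ for some $v\in B'$. We split
\[
R=R^0+R^{\rm sm}+R^{\rm nr}
\]
according to whether $\ell$ is zero, small, or neither. The next lemma replaces the Diophantine condition. It is proved in Section~\ref{s7}.

\begin{lemma}\label{key}
Fix $Q$, a Hamiltonian $R$ on $Q$, and $\mathcal C'$. Let $B'$ be the box containing a uniformly distributed $v\in B$. Then
\[
\mathbb E\,\|R^{\rm sm}\|_{Q'}\le C_s(K_s/K_{s+1})^{1/2}\|R\|_Q .
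\]
\end{lemma}

\subsection{KAM iteration}
A \emph{good} cell $Q$ of level $s$ will carry $H_s=\xi\cdot J+Z_s(J)+R_s$. Here $Z_s$ and $R_s$ are Hamiltonians, holomorphic in $(\xi,I)$, with
\begin{equation}\label{ind}
\|Z_s\|_Q\le K_s^{-1/2+\delta/2},\qquad\|R_s\|_Q\le K_s^{-1/2+\delta/4}.
\end{equation}
We declare $Q'\subset Q$ good if $\|R_s^{\rm sm}\|_{Q'}\le\frac12K_{s+1}^{-1/2+\delta/4}$. Lemma~\ref{key} and Markov's inequality give
\begin{equation}\label{fail}
\mathbb P(Q'\text{ is not good}\mid v\in B)\le C_sK_s^{-\chi\delta/4}.
\end{equation}
Let $\mathcal D_s=\{|\x|_{K_s}<r_s\}$.

\begin{lemma}[Iterative lemma]\label{iter}
For a good $Q'\subset Q$ there are $H_{s+1}$ satisfying \eqref{ind} at level $s+1$ and a map
\[
\Psi_s=(\Phi_s,\psi_s):\mathcal D_{s+1}\times\mathcal O_{Q'}\to\mathcal D_s\times\mathcal O_Q,
\]
holomorphic in $(\x,\xi,I)$, with $\psi_s$ independent of $\x$. On $\Sigma_I$, the map $\Phi_s$ sends solutions of $H_{s+1}(\cdot\,;\xi)$ to solutions of $H_s(\cdot\,;\psi_s(\xi))$. Moreover
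\begin{equation}\label{close}
|\Phi_s-\id|_{K_s},\quad|D_\x\Phi_s-\mathrm{Id}|_{K_s},\quad|\psi_s-\id|_s\ \le K_s^{-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $s$ and use primes for $s+1$.

\textbf{Step 1. The homological equation.} We work on the neighbourhood of $\omega(B')$ of radius $2$ in $|\cdot|_{s+1}$, which lies in $\mathcal O_Q$. There the divisors of $R^{\rm nr}$ satisfy $|\xi\cdot\ell|\ge\eta'$. The Hamiltonian
\[
F=\sum_\m\frac{R^{\rm nr}_\m}{\ii\,\xi\cdot\ell(\m)}\,\m
\]
solves $X_F(\xi\cdot J)=-R^{\rm nr}$. Since $(1+4\delta)q\le\frac12-\delta$,
\begin{equation}\label{F}
\|F\|_{K,r}\le\eta'^{-q}\|R\|_Q\le K^{-0.7\delta}.
\end{equation}
Let $\Phi$ be the time-one map of $F$. Lemma~\ref{field} and Cauchy's estimate give the first two bounds in \eqref{close}.

\textbf{Step 2. The new Hamiltonian.} We have $H\circ\Phi=\xi\cdot J+Z+R^0+R^{\rm sm}+E$, where
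\[
E=\sum_{k\ge1}\frac1{k!}X_F^k\Big(Z+R-\frac{R^{\rm nr}}{k+1}\Big).
\]
By Lemmas~\ref{flow} and \ref{change},
\[
\|E\|_{K',r'}\le C_sK^\chi K^{-0.7\delta}K^{-1/2+\delta/2}\le\tfrac12K'^{-1/2+\delta/4}.
\]
On $\Sigma_I$, replace $R^0$ by $\hat\xi\cdot J+\hat Z$ using Lemma~\ref{integ}. Lemma~\ref{change} gives
\[
\|Z+\hat Z\|_{K',r'}\le(K/K')^{1/2}\cdot2K^{-1/2+\delta/2}\le K'^{-1/2+\delta/2}.
\]

\textbf{Step 3. The frequency shift.} Since $D_j\ge\max(1,t_j)^q$, Lemma~\ref{integ} and \eqref{F} give $|\hat\xi|_{s+1}\le K^{-\delta}$. By Cauchy's estimate and the contraction principle, $\xi\mapsto\xi+\hat\xi(\xi,I)$ has a holomorphic right inverse $\psi$ on $\mathcal O_{Q'}$ with $|\psi-\id|_{s+1}\le K^{-\delta}$. We define $Z'$, $R'$ and $\Phi_s$ by substituting $\psi(\xi)$ for $\xi$ in $Z+\hat Z$, $R^{\rm sm}+E$ and $\Phi$.

For this last substitution we adopt one convention. In $\|R^{\rm sm}\|_{Q'}$, both in Lemma~\ref{key} and in the definition of a good cell, the coefficient suprema are still taken over all of $\mathcal O_Q$. Then $R'$ satisfies \eqref{ind}.
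\end{proof}

In our application every monomial satisfies $|\lambda\cdot\ell|\le2(d-2)$, since this follows from \eqref{res} and is preserved by brackets. The power series of $\Phi_s$ may therefore be differentiated term by term along solutions. The same is true of the map in Lemma~\ref{pre}, because $\sum\la n^{2-2p}<\infty$. All steps preserve reality and gauge invariance when these are present.

\subsection{KAM theorem}

\begin{theorem}\label{KAM}
Let $R$ satisfy \eqref{tuples} and \eqref{res}, uniformly in $c$ and in an auxiliary parameter ranging over any set. Given $\gamma>0$, there are $K_0$ and $\varepsilon$ such that, for each $c$, all cells of $(c,v)$ are good with probability at least $1-\gamma$. For such $v$, and every value of the auxiliary parameter, there are uniformly bounded holomorphic maps
\[
\tilde U(\zeta)=\zeta+O(\|\zeta\|_p^3),\qquad\xi(\zeta)\in\mathcal O,\qquad\|\zeta\|_p<\varepsilon .
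\]
The map $\xi$ depends only on $(\zeta_n\bar\zeta_n)_n$, and $\xi(0)=\omega$. The curve $\tilde U(e^{\ii\omega t}\zeta)$ solves the system $\sum\xi_nz_n\bar z_n+R$ with $\xi=\xi(\zeta)$. In the real case, property \textup{(3)} of Theorem~\ref{th1} holds.
\end{theorem}

\begin{proof}
Include the auxiliary parameter in all coefficient suprema. Choose $K_0$ so that the bounds \eqref{fail} sum to at most $\gamma$. Rescale $z$ by $\varepsilon$ and take $Z_0=0$. By Lemma~\ref{init}, \eqref{ind} holds on every cell of level $0$ if $\varepsilon$ is small.

The map $\Psi^s=\Psi_0\circ\dots\circ\Psi_{s-1}$ takes values in the domain of level $0$. By Cauchy's estimate and \eqref{close}, $\Psi^{s+1}-\Psi^s=O(C_sK_s^{-\delta})$. So $\Psi^s$ converges uniformly at the points $z=\zeta$, $J=0$, $I=\zeta\bar\zeta$, $\xi=\omega$, where $\|\zeta\|_p<1$. The $z$- and $\xi$-components of the limit are $\tilde U$ and $\xi$. Their behaviour at $0$ follows because all Hamiltonians have degree at least $4$.

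By Lemma~\ref{field}, the vector field of $Z_s+R_s$ and its derivative are $O(K_s^{-1-5\delta})$ on $\mathcal D_s$. For $|t|\le K_s$, the solution of $H_s(\cdot\,;\omega)$ starting at $(\zeta,0)$ thus stays within $K_s^{-\delta}$ of $(e^{\ii\omega t}\zeta,0)$. Apply $\Psi^s$ and let $s\to\infty$ in the integral form of the equations. This shows that $\tilde U(e^{\ii\omega t}\zeta)$ is a solution.

The same argument can be started at level $s$. In the real case it shows that our solution is the image under $\Psi^s$ of a solution of $H_s$ with real $\xi$. The linearized flow of the latter has norm at most $2$ in $|\cdot|_{K_s}$ for $|t|\le K_s$. By \eqref{xK} and \eqref{close}, conjugating back costs at most $CK_s^{1/(2q)}$. Take the least $s$ with $|t|\le K_s$, and note that $(1+\chi)/(2q)\le2$.
\end{proof}

\section{Comparison of the two systems}\label{s5}

\subsection{Normalization and Taylor coefficients}\label{s51}
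Compose $\tilde U$ with the map of Lemma~\ref{pre}, and call the result $U_1$. For fixed $\zeta$, each coordinate of $U_1(e^{\ii\vartheta}\zeta)$ is continuous in $\vartheta\in\mathbb T^{\mathcal Z}$. Indeed, it is a uniform limit of compositions of absolutely convergent power series. The Haar average
\[
\mathcal N(\zeta)=\int e^{-\ii\vartheta}U_1(e^{\ii\vartheta}\zeta)\,d\vartheta=\zeta+O(\|\zeta\|_p^3)
\]
is holomorphic and commutes with rotations. On a smaller ball put $U=U_1\circ\mathcal N^{-1}$, and replace $\xi$ by $\xi\circ\mathcal N^{-1}$. The conclusions of Theorem~\ref{KAM} now hold for \eqref{H}, and the average of $U$ is the identity.

Let $U^\sigma_{j,\m}$ be the coefficient in $U_j^\sigma$ of a monomial $\m$ in $\zeta^\pm$. The equations of motion read
\begin{equation}\label{rec}
\big(\omega\cdot\ell(\m)-\sigma\omega_j\big)U^\sigma_{j,\m}
=\sigma\Big((\xi_j-\omega_j)U_j^\sigma+\partial_{z_j^{-\sigma}}P(U;\xi)\Big)_\m .
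\end{equation}
Write $\mathbf e_j$ for the $j$-th unit vector. If $\ell(\m)=\sigma\mathbf e_j$ and $\m\ne\zeta_j^\sigma$, then $U^\sigma_{j,\m}=0$ by the normalization, and \eqref{rec} gives a coefficient of $\xi_j$. Otherwise, for rationally independent frequencies, it gives $U^\sigma_{j,\m}$. So all coefficients are determined by induction on the degree.

Let $|\m|_1$ be the sum of the moduli of the indices of $\m$. By induction, $U^\sigma_{j,\m}=0$ unless $j$ is a signed sum of these indices. In particular $|j|\le|\m|_1$. A coefficient of $\xi_n$, say that of $\m''$, enters \eqref{rec} only with a complementary factor of $\m$ of length at least $|n|$. It is computed from the monomial $\zeta_n\m''$, and $|\zeta_n\m''|_1\le|\m|_1$. Hence the recursion closes on the monomials with $|\m|_1\le M$, and there it involves only the modes $|n|\le M$.

\subsection{Dependence on $c^{-2}$}
Let $\Delta_d$ be the homogeneous part of degree $d$ of $U^c-U^\infty$, where $U^c$ has the matched frequencies. Cauchy's estimate gives $\|\Delta_d(\zeta)\|_p\le C^d\|\zeta\|_p^d$.

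\begin{lemma}\label{comp}
There is a set of $v$ of measure at least $1-\gamma$, independent of $c$, on which the following holds whenever $U^c,U^\infty$ exist with rationally independent frequencies. If $\zeta$ is supported in $|n|\le m$, where $m\ge1$ is an integer and $dm\le\sqrt c$, then
\[
\|\Delta_d(\zeta)\|_p\le C^dm^3c^{-2}\|\zeta\|_p^d .
\]
\end{lemma}

\begin{proof}
For an integer $M\ge1$ and a complex number $0<|\alpha|<(4M^3)^{-1}$, consider
\begin{gather*}
H^{M,\alpha}=\sum_n(\alpha^{-1}+\xi_n)z_n\bar z_n+\frac1{2\pi}\int_0^{2\pi}g(u)\,dx,\\
u=\sum_{|n|\le M}(2+2\alpha\xi_n)^{-1/2}(z_n\phi_n+\bar z_n\bar\phi_n),
\end{gather*}
where $|\xi_n-n^2/2|<3/4$. Take $M=dm$. Solve \eqref{rec} up to degree $d$, for $|\m|_1\le M$, with the frequencies $\alpha^{-1}+\omega_n^\infty$. Let $W(\alpha)$ be the part of degree $d$, evaluated at $\zeta$.

Each divisor has the form $k/\alpha+y$ with $k\in\Z$ and $|y|\le2M^2$. For $k\ne0$ its inverse is holomorphic on the disc and vanishes at $\alpha=0$. So $W$ is holomorphic on the whole disc. At $\alpha=0$ only the gauge equivariant coefficients survive, and they solve the NLS recursion. Therefore $\Delta_d(\zeta)=W(c^{-2})-W(0)$ if $c^{-2}$ lies in the disc. If it does not, the claim is trivial. By the Schwarz lemma it remains to show that $\|W(\alpha)\|_p\le C^d\|\zeta\|_p^d$.

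Apply Lemma~\ref{pre} to $H^{M,\alpha}$ with $\lambda_n=\alpha^{-1}+n^2/2$ and $\kappa_n=1$. The remainder involves only the modes $|n|\le M$. By \eqref{res}, its terms with $\sum\sigma_i\ne0$ have degree greater than $M+1$. Delete them. What is left is gauge invariant and satisfies \eqref{tuples} and \eqref{res} for $c=\infty$.

Now apply Theorem~\ref{KAM} once, with $(M,\alpha)$ as the auxiliary parameter. Its maps are gauge equivariant, so restoring the term $\alpha^{-1}\sum z_n\bar z_n$ just adds $\alpha^{-1}$ to the frequencies in the invariance equation. Undo the preliminary transformation and normalize. We obtain uniformly bounded holomorphic maps that satisfy \eqref{rec} for $H^{M,\alpha}$ up to degree $M\ge d$. For non-real $\alpha$ the frequencies are rationally independent, so the part of degree $d$ is $W(\alpha)$. Cauchy's estimate gives the bound, and continuity extends it to real $\alpha$.
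\end{proof}

\section{Proof of the main theorems}\label{s6}

\subsection{Proof of Theorem~\ref{th1}}
Combine Lemma~\ref{pre}, Theorem~\ref{KAM} and Section~\ref{s51}, and recover $V$ from $\xi$. Rational dependence occurs only on a null set. For the bounds on the actions, take $C\varepsilon_*^2\le1/2$. \qed

\subsection{Proof of Theorem~\ref{th2}}
\textbf{Step 1. The sets.} Use the matched frequencies, and $\gamma/4$ in place of $\gamma$. Let $\mathcal G_\infty$ consist of those $v$ in the set of Lemma~\ref{comp} for which $\omega^\infty$ is rationally independent and all shared cells, of both kinds, are good. Let $\mathcal G_c$ consist of those $v\in\mathcal G_\infty$ for which $\omega^c$ is rationally independent and all cells of $(c,v)$ are good. These sets have measure at least $1-\gamma$.

Let $c\notin\mathcal E$ be large. Up to a null set, a point of $\mathcal G_\infty\setminus\mathcal G_c$ fails at a step with $K_{s+1}>c^{b/10}$. Summing \eqref{fail} over these steps gives $Cc^{-\beta}$ with $\beta=b\chi\delta/50$. As $p\to\infty$, we have $b\to\infty$ while $\delta$ stays bounded below.

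\textbf{Step 2. The rate.} Let $\zeta^m$ be the truncation of $\zeta$ to $|n|\le m$. For dyadic $m$ with $2dm\le\sqrt c$, Lemma~\ref{comp} and Cauchy's estimate give
\[
\|\Delta_d(\zeta^{2m})-\Delta_d(\zeta^m)\|_p\le C^dm^{3-4a}c^{-2}\|\zeta\|_p^{d-1}\|\zeta\|_{p+4a}.
\]
Here $m^{3-4a}c^{-2}\le m^{-1}c^{-2a}$, which is summable over dyadic $m$. Lemma~\ref{comp} also bounds $\Delta_d(\zeta^1)$. For the last truncation $m\sim\sqrt c/d$, use the general bound on $\Delta_d$ and $\|\zeta-\zeta^m\|_p\le m^{-4a}\|\zeta\|_{p+4a}$. Altogether
\[
\|\Delta_d(\zeta)\|_p\le C^dc^{-2a}\|\zeta\|_p^{d-1}\|\zeta\|_{p+4a}.
\]
For $d>\sqrt c$ this follows directly from the general bound. Summing over $d$ gives $\|U^c(\zeta)-U^\infty(\zeta)\|_p\le Cc^{-2a}\|\zeta\|_{p+4a}$.

Apply this at $e^{\ii\omega^ct}\zeta$. The map $U^\infty$ is Lipschitz and gauge equivariant. The points $e^{\ii(\omega^c-c^2)t}\zeta$ and $e^{\ii\omega^\infty t}\zeta$ agree for $|n|\le\sqrt c$, so their distance is at most $2c^{-2a}\|\zeta\|_{p+4a}$. This proves \eqref{rate}. \qed

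\begin{remark}\label{weights}
The theorems with $p=4$ bound the coefficients of degree $d$ of $U_j$ by $C^d\la j^{-4}\prod\la{n_i}^4$. Lemma~\ref{comp} gives the same bound for $\Delta_d$ with the factor $m^3c^{-2}$. For $\sigma>1$ and $r>0$, the sequence $y_n=\la n^{4-p}e^{-r\ln^\sigma\la n}$ satisfies $y*y\le Cy$. Summing the series and repeating Step 2 gives (1), (2) and \eqref{rate} with the weight $\la n^pe^{r\ln^\sigma\la n}$, on a smaller ball.
\end{remark}

\subsection{Proof of Theorem~\ref{th3}}
(i) Let $n=\lceil4\sqrt c\rceil$ and $y=e^{-\ii c^2t}z$. Suppose that $\|y-\varphi\|_p\le\varepsilon\la n^{-4a}/10$ on $[0,1]$. Then $|y_n-\varphi_n|\le|\zeta_n|/10$, and
\[
|z_m|\le3\varepsilon\la m^{-p}\min(\la m,\la n)^{-4a}\qquad\text{for all }m.
\]
This weight defines a convolution algebra, uniformly in $n$. So the nonlinear terms in the equations for $y_n$ and $\varphi_n$ are $O(\varepsilon^2|\zeta_n|)$. Their linear frequencies differ by at least $n^4/(8c^2)-4>\pi$ for large $c$. At some $t\le1$ the linear phases are opposite, and then
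\[
|y_n(t)-\varphi_n(t)|\ge|y_n(0)+\varphi_n(0)|-C\varepsilon^2|\zeta_n|\ge|\zeta_n|/2 .
\]
This contradiction proves (i).

(ii) Fix $m\ge11$ with $4m-8>p(2m+10)$. Take $\tilde g(y)=y^2+\alpha y^m$ with $\alpha\in\mathbb R$; this comes from an even polynomial $g$.

\textbf{Step 1. Very small divisors.} Let $N$ be large. Let $\ell^0$ have $m-2$ entries $+1$ in $(N,2N]$ and $m-2$ entries $-1$ in $(2N,3N]$. Put $s_i=-\sum n^i\ell_n^0$. Then $s_1\ge2$ and $s_1\equiv s_2\pmod2$. Define the integer $k$ by
\[
2k-1+(s_1-1)(2N^3-s_1+1)=s_2,
\]
and set $\ell=\ell^0+\mathbf e_k-\mathbf e_{k-1}+\mathbf e_{N^3}-\mathbf e_{N^3-s_1+1}$. Since $-CN^4\le k\le-N^3/2$, the vector $\ell$ has $2m$ distinct indices, whose product is $O(N^{2m+10})$. Also $\sum n^i\ell_n=0$ for $i=0,1,2$, so $\omega\cdot\ell=v\cdot\ell$.

The number of these vectors is comparable to $N^{2m-4}$, and they are pairwise linearly independent. Put $\epsilon=N^{4-2m}$. Each event $|v\cdot\ell|\le\epsilon$ has probability comparable to $\epsilon$, and any two occur together with probability $O(\epsilon^2)$. By the second moment method, their union has probability at least $1/C$. Along $N_{i+1}=N_i^5$ these unions are independent, so almost surely infinitely many occur. Almost surely, for all large $N=N_i$, we also have $|\omega\cdot\ell'|\ge N^{-17}$ for every $\ell'$ supported in $|n|\le CN^4$ with $0<|\ell'|\le4$.

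\textbf{Step 2. A double pole.} Take such an $\ell$, choose $j$ with $\ell_j=1$, and let $\m=\zeta_j\prod_{\ell_n=1}\zeta_n\prod_{\ell_n=-1}\bar\zeta_n$. This monomial contains no pair. So \eqref{rec} determines $U^+_{j,\m}$ without reference to $\xi-\omega$ or to the normalization. It is an affine function of $\alpha$. Its slope $a_\m$ comes from the terms with one vertex of degree $4$ and one of degree $2m$. The outer divisor is $\omega\cdot\ell$. The inner one is $\omega\cdot\ell'$ or $\omega\cdot(\ell-\ell')$, where $\ell'$ belongs to the vertex of degree $4$.

The case $\ell'=0$ occurs only in the term $2(U^+U^+U^-)_j$, and in two ways. Either the inputs are $U_n^+,\zeta_j,\bar\zeta_n$ with $\ell_n=-1$, in $2m$ arrangements. Or they are $\zeta_j,\zeta_n,U_n^-$ with $\ell_n=1$, in $2m-1$ arrangements. The relevant coefficient of $U_n^\pm$ has slope $\pm(m!)^2/(\omega\cdot\ell)$. Hence
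\[
a_\m=\frac{2(m!)^2}{(\omega\cdot\ell)^2}+O\Big(\frac{N^{17}}{|\omega\cdot\ell|}\Big),\qquad\text{so}\qquad|a_\m|\ge N^{4m-8}.
\]
If $U$ is bounded on a ball of $\B_p$, Cauchy's estimate gives $U^+_{j,\m}=O(N^{p(2m+10)})$. For almost every $v$, this bound can hold for at most one $\alpha$. The Borel sets of $v$ on which it holds are therefore essentially disjoint for distinct $\alpha$. All but countably many of them are null. \qed

\section{Measure estimate}\label{s7}

\begin{proof}[Proof of Lemma~\ref{key}]
Write $K=K_s$, $K'=K_{s+1}$, $\theta=K/K'$, $\eta'=\eta_{s+1}$ and $\mu=\mu_{s+1}$. Take a cover of $R$ on $Q$. It does not depend on $v\in B$. Rescale it as in Lemma~\ref{change}, and keep the terms with small $\ell$. Powers of $d$ are absorbed by the factor $e^{-\rho d/2}$ in \eqref{ee}, at a cost $C_s$. By \eqref{ratios}, it suffices to gain a factor $d^C\theta^{1+4\delta}=d^C\eta'/\eta_s$.

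This gain is deterministic in four cases. If $\la{n_3^*}\ge\mu$, then $\nu_{n_3^*}\le\theta^2$. If $\kappa_{n_4^*}\ge K'$, then $\nu_{n_3^*}\nu_{n_4^*}\le\theta^{1+4\delta}$. If $\la h\ge\mu$, then $\Lambda_\pi'=\theta^2\Lambda_\pi$. If $d\ge\mu$, then $1\le d^{2b}\theta^2$. So we may assume
\begin{equation}\label{rest}
d,\ \la h,\ \la{n_3^*}<\mu,\qquad\kappa_{n_4^*}<K' .
\end{equation}

\textbf{Case 1. $Q'$ is individual.} Each $\omega_n$ varies by at most $2\eta'$ on $B'$. So a small $\ell$ satisfies $|\omega(v)\cdot\ell|\le5d\eta'$.

A small $\ell$ has an index $n$ with $\kappa_n<K'$. For $|\ell|\ge4$ this follows from \eqref{rest}. If $|\ell|=2$, then $\ell=\pm(\mathbf e_n+\mathbf e_{n'})$, or $\ell=\mathbf e_n-\mathbf e_{n'}$ with $|n|\ne|n'|$. In that case $\kappa_n,\kappa_{n'}\ge K'$ would give $|\omega\cdot\ell|\ge1/4$.

By \eqref{ball}, each term is therefore kept with probability at most $Cd\eta'/\eta_s$. This settles $S_2$ and the diagonal patterns in $S_1$. For the other patterns in $S_1$, we split the supremum over $j$ into three ranges.

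If $\kappa_j\le K'$, then $D_j'=A_j'=1$, so this range is dominated by the new $S_2$.

If $K'<\kappa_j\le K^{L+1}$, then $\tau_j=\tau_j'=1$ and $D_j'\le\theta^{1/2}D_j$. This is already the required factor.

Let $\kappa_j>K^{L+1}\ge K^2\mu^4$. Both $j$ and $j'=\pm j+h$ are much larger than $\mu$ in modulus. Hence all indices of the fixed factor $\m$ are below $\mu$, and
\[
\omega\cdot\ell(\m)\in c^2\Z+O(\mu^3),\qquad|\omega\cdot\ell(\m)|\le2c^2\mu^2\ll\omega_j .
\]
If $\ell$ is small, $\omega_j$ and $\omega_{j'}$ must occur with opposite signs. Also $h\ne0$. Indeed, $j'=j$ would make the pattern diagonal, and $j'=-j$ is excluded by momentum or by $j'\in\mathcal Z$. Thus
\[
\omega_j-\omega_{j'}=\pm ch+O(c|h|\kappa_j^{-2}+\kappa_j^{-1}),\qquad1\le|h|<\mu .
\]
Smallness now forces $c\le C\mu^3$. The error term is then $O(K^{-2})=O(\eta')$. So if any term of $\pi$ in this range is kept, we have $|\omega(v)\cdot\ell(\m)\pm ch|\le Cd\eta'$ for one of the signs. This event does not depend on $j$. If $\ell(\m)\ne0$, then $|\ell(\m)|\ge2$, so $\ell(\m)$ has an index of modulus at most $n_4^*$ and \eqref{ball} applies. If $\ell(\m)=0$, the event is empty unless $Cd\eta'\ge1$. In both cases its probability is at most $Cd\eta'/\eta_s$.

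\textbf{Case 2. $Q'$ is shared.} Let $\ell$ be small for some $c\in\mathcal C'$. Then $|\lambda\cdot\ell|\le d$ by \eqref{law}. We claim that $\ell$ is supported in $|n|\le\mu^4$.

Suppose not. By \eqref{poly} and \eqref{rest}, $\pm\ell=\mathbf e_n\pm\mathbf e_{n'}+\ell^0$, where $|n|>\mu^4$, $\big||n|-|n'|\big|\le\mu^2$, and $\ell^0$ has indices below $\mu$. Hence
\[
\lambda_n\pm\lambda_{n'}=2kc^2+O(\mu^3),\qquad k\in\Z,\quad|k|\le\mu,
\]
where the term $2kc^2$ is absent if $c=\infty$. With the minus sign we have $|n|\ne|n'|$, as in Case 1. Then $\mu^4/4\le|\lambda_n-\lambda_{n'}|\le c\mu^2$, which is impossible. With the plus sign, $c$ must be finite and $k\ge2$. Put $m=|n|+|n'|$. Then $\lambda_{m/2}=kc^2+O(\mu^4)$, so
\[
|m-2c\sqrt{k^2-1}|\le C\mu^4/c<c^{-1/2}.
\]
This contradicts $c\notin\mathcal E$ and proves the claim.

For finite $c$ it follows that $\sum\ell_n=0$, since $c^2\gg\mu^9$. Thus $\omega^c\cdot\ell=\omega^\infty\cdot\ell$. So smallness for some $c$ implies $|\omega^\infty(v)\cdot\ell|\le4d\eta'$. This event does not depend on $c$, and has probability at most $Cd\eta'/\eta_s$. This settles the diagonal patterns.

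The event also forces $|\sum n^2\ell_n|\le2d$. For a non-diagonal pattern this leaves at most $Cd$ values of $j$. Indeed, $\sum n^2\ell_n$ is a nonconstant integer polynomial in $j$ of degree at most two, unless the monomial is $\m z_j^{\sigma}z_{-j}^{-\sigma}$. In that case momentum determines $j$. Each of these values contributes at most $\Lambda'_\pi\sup_cD_j'e'_{\pi j}$ to each of $S_1$ and $S_2$. Taking expectations finishes the proof.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{count}}\label{a1}
Here $\lesssim$ allows a factor $C^d$, and we fix the signs $\sigma_i$. For dyadic $T$, let $S_T$ be the sum of $x_{n_3}\cdots x_{n_k}$ over the tuples with $T\le\kappa_{n_1}<2T$. It suffices to prove $S_T\lesssim T$. As a function of a real variable, $\lambda$ satisfies $\lambda'=n/\kappa$ and $\lambda''=\kappa^{-3}$.

Fix $n_3,\dots,n_k$, and consider $\sum\sigma_i\lambda_{n_i}$ as a function of $n_1$. If $\sigma_1=-\sigma_2$, then $n_1-n_2$ is a nonzero constant, and the first derivative has modulus at least $(2T)^{-3}$. If $\sigma_1=\sigma_2$, the same holds for the second derivative. So $S_T\lesssim T^3$, which is enough for $T\le10d$. This includes the cases $c=\infty$ and $k=2$. Now let $T>10d$. Then $|n_1|\sim cT$ and $|n_2|\ge|n_1|/d\ge5c$.

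\textbf{Case 1. $|n_3|>|n_2|/2$.} Two of the first three entries have the same sign. Fix the remaining one, in $\lesssim cT$ ways, and fix $n_4,\dots,n_k$. By convexity, the two entries can be chosen in $\lesssim\min(T^{3/2},cT)\le T^{3/4}(cT)^{1/2}$ ways. Since $x_{n_3}\lesssim(cT)^{-3/2}T^{1/4}$, the contribution is $\lesssim T$.

\textbf{Case 2. $|n_3|\le|n_2|/2$.} We first show that
\begin{equation}\label{34}
c\lesssim\la{n_3}\la{n_4}.
\end{equation}
We may assume $\la{n_3}\le c/(Cd)$. Then $\lambda_{n_1}\ge10dc^2$ forces $\sigma_1=-\sigma_2$. The number $h=|n_1-n_2|$ satisfies $1\le h\le d|n_3|$, and $ch/2\le|\lambda_{n_1}-\lambda_{n_2}|\le ch$. Since $0\le\lambda_n-c^2\le n^2/2$, resonance forces $\sum_{i\ge3}\sigma_i=0$. Using $|n_3|\le h+d|n_4|$, we get
\[
ch/2\le d+\sum_{i\ge3}n_i^2\le d+h|n_3|+2d|n_3n_4| .
\]
This proves \eqref{34}.

Fix $n_1,n_4,\dots,n_k$, and let $\la{n_3}\sim M$ with $M$ dyadic. Momentum determines $n_2$ from $n_3$. The derivative of $\sum\sigma_i\lambda_{n_i}$ in $n_3$ has modulus $|\lambda'(n_3)-\lambda'(n_2)|\ge c/(C\kappa_M^2)$, because $|n_2|\ge2\max(c,|n_3|)$. This holds on a bounded number of intervals. Hence $n_3$ takes $\lesssim1+\min(M,\kappa_M^2/c)$ values.

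If $M\ge c$, this number is $\lesssim M^{3/4}(\kappa_M^2/c)^{1/4}\sim c^{1/2}\kappa_M^{5/4}$. Its product with $x_M$ is $\lesssim c^{-1}M^{-b}$. If $M<c$, the number is $\lesssim1$, and \eqref{34} gives $x_{n_3}x_{n_4}\lesssim c^{-1}M^{-b}\la{n_4}^{-1-b}$. Sum over $M$, over $n_4,\dots,n_k$, and over the $\lesssim cT$ values of $n_1$. The result is $\lesssim T$. \qed

\subsection{Proof of Lemma~\ref{flow}}\label{a2}
Formula \eqref{norm} defines a norm for any one-form $y=(y_\va)$, with $y_\va$ in place of $\partial_\va H$. For a series $f$ and a variable $\va$, put $|f|_\va=\sum_\m\sup_c\underline f_\m[\m]/[\va]$. For a vector field $Y=(Y^\va)$ put
\[
\|Y\|=\sum_\sigma N_\sigma\big((Y^{z_j^\sigma})_j\big)+\sup_j|Y^{J_j}|_{J_j}.
\]
Then $|Y^\va|_\va\le\|Y\|$ for every $\va$, because $D_j,\Lambda_\pi\ge1$.

\textbf{Step 1. Products and substitutions.} Multiplying covers gives $N_o((f_jg_j)_j)\le N_o(f)N_0(g)$ and $N_\sigma((z_j^\sigma g_j)_j)\le N_0(g)$. Write \eqref{XF} as $X_F=\mathsf P(\x)\,dF$. Since $\tau_j\le1$ and $\tau_j[z_j]^2=2[J_j]$,
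\begin{equation}\label{P}
\|\mathsf P(\id+Y)\,y\|\le C\|y\|\qquad\text{if }\|Y\|\le1 .
\end{equation}
Let $N_o^+$ be the norm with $r$ increased by $\rho/2$. If $C\|Y\|\le\rho$, we claim that
\begin{equation}\label{subs}
\begin{aligned}
N_o\big(f\circ(\id+Y)-f\big)&\le C\rho^{-1}\|Y\|N_o^+(f),\\
N_o\big((Df)\circ(\id+Y)\cdot W\big)&\le C\rho^{-1}\|W\|N_o^+(f).
\end{aligned}
\end{equation}
Expand a monomial $\pi(j)$ after the substitution. Each factor $\va$ is kept or replaced by $Y^\va$; in the second line, exactly one factor is replaced by $W^\va$ instead. Replacing a fixed factor leaves the moving factor unchanged, and multiplies the cost by at most $|Y^\va|_\va$.

Replacing the moving factor by a pattern $\pi'$ composes the two affine maps. The new pattern has coefficients $e_{\pi j}e_{\pi',\pm j+h}$, and its weight $\Lambda$ is at most $C\Lambda_\pi\Lambda_{\pi'}$. If $\pi$ is not diagonal, we bound the second coefficient by its supremum. If $\pi$ is diagonal, both coefficients have the same index $j$, and the new pattern is diagonal whenever $\pi'$ is. In $S_2$ we then bound the first coefficient by its supremum. In all cases the cost is multiplied by at most $C\|Y\|$.

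For a pattern of degree $d$ the total factors are $(1+C\|Y\|)^d-1$ and $Cd\|W\|(1+C\|Y\|)^d$. Lowering $r$ gains $e^{-\rho(d-1)/2}$. This proves \eqref{subs}.

\textbf{Step 2. The flow.} We give a power series in $t$ the sum of the norms of its coefficients. Estimates \eqref{P} and \eqref{subs} remain valid, and integration in $t$ does not increase the norm. The flow $\Phi_t=\id+Y$ satisfies
\[
Y=\int_0^t\mathsf P(\id+Y)\,dF\circ(\id+Y)\,dt' .
\]
The Picard iterates stabilize order by order in $t$. By induction they satisfy $\|Y\|_{r-\rho/2}\le C\|F\|_r$, and hence so does $Y$.

Put $y_\va=\big(\partial_\va(H\circ\Phi_t)\big)\circ\Phi_{-t}$. Then $y(0)=dH$ and $\dot y_\va=\sum_{\mathsf b}y_{\mathsf b}\,(\partial_\va X_F^{\mathsf b})\circ\Phi_{-t}$. Since $\mathsf P$ is antisymmetric, this reads
\[
\dot y_\va=-D(\partial_\va F)\cdot\mathsf Py+
\begin{cases}
\ii\sigma\,(y_\va\,\partial_{J_j}F-y_{J_j}\partial_\va F),&\va=z_j^\sigma,\\
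0,&\va=J_j,
\end{cases}
\]
where $\mathsf P$ and the derivatives of $F$ are evaluated at $\Phi_{-t}$. By Step 1,
\[
\|y-dH\|_{r-\rho/2}\le C\rho^{-1}\|F\|_r\|y\|_{r-\rho/2}.
\]
Applied to truncations in $t$, this gives $\|y\|_{r-\rho/2}\le2\|H\|_r$. Finally $\partial_\va(H\circ\Phi_t)=y_\va\circ\Phi_t$. One more use of \eqref{subs} gives
\[
\|H\circ\Phi_t-H\|_{r-\rho}\le C\rho^{-1}\|F\|_r\|H\|_r .
\]
The coefficient of $t^k$ on the left is $X_F^kH/k!$. \qed

\end{document}
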